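\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Unbounded solutions of the Boltzmann equation]{Unbounded solutions of the Boltzmann equation with small amplitude initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cutoff Boltzmann equation is known to have global bounded solutions for data of large amplitude, provided the relative entropy and an integral norm are small. We show that smallness of the amplitude cannot replace such a condition. For hard spheres and all cutoff hard and soft potentials in $\R^3$, there are smooth, spatially localized perturbations of the Maxwellian, arbitrarily small in the weighted $L^\infty$ norm together with any number of derivatives, whose mass density exceeds any prescribed level. Their weighted $L^\infty$ norm blows up in finite time. This behavior is generic. Among continuous data tending to equilibrium at infinity, those with a global solution in the usual weighted $L^\infty$ space are nowhere dense, and those with a global solution of bounded density form a meager set. There is no force and no boundary.
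\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{B}
F_t+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0\ge0,\qquad (x,v)\in\R^3\times\R^3 .
\end{equation}
The collision operator is $Q=Q_+-Q_-$, with
\begin{align*}
Q_+(F_1,F_2)&=\int_{\R^3}\int_{\mathbb S^2}B\,F_1(v_*')F_2(v')\,d\omega dv_*,\\
Q_-(F_1,F_2)&=\nu[F_1]F_2,\qquad \nu[F_1]=\int_{\R^3}\int_{\mathbb S^2}B\,F_1(v_*)\,d\omega dv_*,
\end{align*}
where $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v_*+[(v-v_*)\cdot\omega]\omega$. Writing $\theta$ for the angle between $v-v_*$ and $\omega$, we assume throughout that
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma b(\theta),\qquad -3<\gamma\le1,\qquad 0<b(\theta)\le C|\cos\theta|\ \text{ a.e.}
\end{equation}
Hard spheres correspond to $\gamma=1$, $b=|\cos\theta|$. The reference equilibrium, the perturbation and the mass density are
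\[
\mu=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad f=\frac{F-\mu}{\sqrt\mu},\qquad \rho_F=\int_{\R^3}F\,dv ,
\]
and we set $w_\beta=\jp v^\beta$, $\jp v=(1+|v|^2)^{1/2}$.

\medskip

For general data, \eqref{B} is known to have global solutions only in the renormalized sense of DiPerna and Lions \cite{DL}. Near $\mu$ there is a classical theory going back to Ukai \cite{Uk}. In the whole space it uses two smallness assumptions, one on the amplitude $\|w_\beta f_0\|_{L^\infty}$ and one on an integral of $f_0$; see \cite{UY,Guo10}. Duan, Huang, Wang and Yang \cite{DHWY} removed the first. They proved that if $\beta>\max\{3,3+\gamma\}$ and $\|w_\beta f_0\|_{L^\infty}\le\bar M$ with $\bar M\ge1$, and if the relative entropy of $F_0$ and $\|f_0\|_{L^1_xL^\infty_v}$ are small in terms of $\bar M$, then the solution is global and
\begin{equation}\label{DH}
\sup_{t\ge0}\|w_\beta f(t)\|_{L^\infty}\le C\bar M^2 .
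\end{equation}
Extensions are found in \cite{DW,DKL,Li}. The right side of \eqref{DH} involves only the amplitude, and one would like to know whether some such bound survives without the integral condition. Bounds that are uniform in time are also the hypothesis of the conditional theories of Desvillettes and Villani \cite{DV} and of He, Jiang, Kim, Lee and Park \cite{HJKLP}. For hard spheres in one space dimension, unconditional pointwise bounds were recently obtained by Zhu \cite{Zhu}.

The negative results known to us in three dimensions concern other kernels or rough data. Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ}, following the work \cite{BCGJVY} on the Landau equation, constructed large solutions whose density blows up in finite time when $\sqrt3<\gamma\le2$. That range is disjoint from \eqref{kernel}. For hard spheres, there is ill-posedness by norm deflation at low Sobolev regularity \cite{CGSZ,CSZ}, and non-uniqueness of renormalized solutions has been announced in \cite{OAI}. We are not aware of an earlier example, for any kernel in \eqref{kernel}, of a datum with a Gaussian upper bound that fails to generate a global solution of bounded density.

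The aim of this paper is to show that such data exist arbitrarily close to equilibrium, and that they are typical.

To state the results, put
\[
W_a(v)=e^{-a|v|^2},\qquad \|F\|_a=\|F/W_a\|_{L^\infty}.
\]
By a \emph{solution on $[0,T]$} we mean a mild solution with $\sup_{t\le T}\|F(t)\|_a<\infty$ for some $a>0$. The exponent $a$ may depend on $T$. Such solutions are unique, and we denote their maximal time of existence by $T^*$. For $\beta>3$, let $T_\beta\le T^*$ be the supremum of the times up to which $\|w_\beta f(t)\|_{L^\infty}$ stays bounded. This is the lifespan in the sense of \cite{DHWY}. The local existence time in \cite[Section 2]{DHWY} depends only on that norm, so
\[
T_\beta<\infty\quad\Longrightarrow\quad \lim_{t\uparrow T_\beta}\|w_\beta f(t)\|_{L^\infty}=\infty .
\]

\begin{theorem}[Unlimited Growth from Small Amplitude]\label{thm1}
Assume \eqref{kernel}, and let $\beta>3$ and $k\in\mathbb N$. For every $\eta>0$ and $A>0$ there is a smooth datum $F_0=\mu+\sqrt\mu f_0>0$, with $f_0=0$ for large $|x|$ and
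\begin{equation}\label{small}
\sum_{|\alpha|\le k}\|w_\beta\,\partial^\alpha_{x,v}f_0\|_{L^\infty}\le\eta,
\end{equation}
such that at some time $t_0<T^*$,
\begin{equation}\label{large}
\rho_F(t_0,0)>A,\qquad F(t_0,0,v)\ge e^{-|v|^2/8}\quad\text{for all large }|v| .
\end{equation}
In particular $T_\beta\le t_0$, so $\|w_\beta f(t)\|_{L^\infty}$ blows up in finite time.
\end{theorem}

For the second result, let
\[
\cD=\big\{F_0=\mu+\sqrt\mu f_0\ge0:\ w_\beta f_0\in C_0(\R^3\times\R^3)\big\},
\]
where $C_0$ denotes the continuous functions vanishing at infinity. With the distance $\|w_\beta(f_0-\tilde f_0)\|_{L^\infty}$ this is a complete metric space. It contains data of every amplitude.

\begin{theorem}[Generic Unboundedness]\label{thm2}
Assume \eqref{kernel} and let $\beta>3$.
\begin{enumerate}
\item[(a)] The data with $T_\beta=\infty$ form a nowhere dense subset of $\cD$.
\item[(b)] The data with $T^*=\infty$ and $\sup_{t,x}\rho_F<\infty$ form a meager subset of $\cD$.
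\end{enumerate}
\end{theorem}

Baire's theorem then gives the following.

\begin{corollary}\label{cor}
For every $\eta>0$ there is $F_0\in\cD$ with $\|w_\beta f_0\|_{L^\infty}\le\eta$ such that either $T^*<\infty$, or the solution is global and
\[
\limsup_{t\to\infty}\|\rho_F(t)\|_{L^\infty}=\infty .
\]
\end{corollary}

\begin{remark}
Thus \eqref{B} is not globally well-posed in the space of \cite{UY,Guo10,DHWY} on any ball around $\mu$, however small. Without an integral condition, no function of the initial amplitude bounds even the density, so \eqref{DH} cannot be repaired by changing the velocity weight. Nor can the integral condition be replaced by its uniformly local version: the relative entropy of our data is small on every unit ball.
\end{remark}

\begin{remark}
These results do not settle whether the density can become infinite in finite time. The blow-up at $T_\beta$ is a loss of the fixed weight $w_\beta\mu^{-1/2}$, and the solution of Theorem \ref{thm1} continues past $T_\beta$ with a wider Gaussian tail. We do not know which alternative holds in Corollary \ref{cor}. We also make no claim that a single datum of finite relative entropy produces an unbounded density.
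\end{remark}

We now describe the proof. The mechanism is the focusing of sound. The acoustic group in $\R^3$ is unbounded on $L^\infty$, but this linear fact gives no information once the wave is no longer small. We use instead self-similar Euler flows whose sound speed at the center is $(1-t)^{-\delta}$, with $\delta$ very small. Their initial data differ from a state of rest by $O(\sqrt\delta)$ on the relevant ball. They gain little on each dyadic scale, but the total gain is unlimited. Continuous implosions with exponents in this range were constructed by Jenssen \cite{Je}; see also \cite{JT}, and \cite{MRRS} for smooth implosions. We need smallness and $C^1$ regularity across the sonic cone, so we give a direct construction. The $C^1$ regularity lets us smooth the flow and still follow it to any prescribed density.

The next step is to find a Boltzmann solution close to this flow on a large spatial scale. The Euler limit of Guo, Jang and Jiang \cite{GJJ} requires the temperature to vary by less than a factor two, whereas here the ratio is arbitrarily large. We prove the limit with no such restriction for all kernels \eqref{kernel}. The argument combines Caflisch's decomposition of the remainder \cite{Caf} (see also \cite{DuLi}), an operator splitting in the style of Gualdani, Mischler and Mouhot \cite{GMM}, and the control of $L^\infty_v$ by $L^1_v$ as in \cite{DHWY}. A spreading argument of the type used for lower bounds in \cite{PW,Mo} then turns a hot region into a heavy tail. Finally, the whole construction can be placed far out in any given global solution, which yields Theorem \ref{thm2}.

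Section 2 collects the local theory and some estimates on the linearized operator, whose proofs are in the appendix. The focusing flows are built in Section 3, and the Euler limit is proved in Section 4. Section 5 contains the proofs of Theorems \ref{thm1} and \ref{thm2}.

\medskip
\noindent{\bf Notations.} We write $D=\partial_t+v\cdot\nabla_x$ and $\gamma_+=\max\{\gamma,0\}$. Constants $C$ may change from one occurrence to the next. They do not depend on $\delta$ in Section 3 or on $\eps$ in Sections 4 and 5. The \emph{moments} of a function of $v$ are its integrals against $1,v,|v|^2$.

\section{Preliminaries}

Since $W_a(v')W_a(v_*')=W_a(v)W_a(v_*)$, we have
\begin{equation}\label{QW}
Q_\pm(W_a,W_a)\le C_a\jp v^\gamma W_a ,
\end{equation}
with $C_a$ locally bounded in $a>0$. This gives the following local theory.

\begin{proposition}[Local Theory]\label{local}
Let $F_0\ge0$ be continuous, with $\|F_0\|_a<\infty$ for some $a>0$.
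\begin{enumerate}
\item[(a)] There is a solution for a short time. A solution on $[0,T]$ is unique, continuous and nonnegative.
\item[(b)] Suppose $DG=Q(G,G)+E$ in the mild sense on $[0,T]$, with $\sup_t\|G(t)\|_a\le K$. If $d=\|F_0-G(0)\|_a+\sup_t\|E(t)\|_a$ is small in terms of $a,K,T$, then the solution exists on $[0,T]$ and $\sup_t\|F(t)-G(t)\|_{a/2}\le C_{a,K,T}\,d$.
\item[(c)] If $F_0\in\cD$ and $T<T^*$, then for some $a'>0$,
\[
\lim_{|x|\to\infty}\ \sup_{t\le T,\,v\in\R^3}|F(t,x,v)-\mu(v)|/W_{a'}(v)=0 .
\]
\end{enumerate}
\end{proposition}

For a function $\Phi(v)$ define
\begin{align*}
\cK_\Phi g&=Q_+(\Phi,g)+Q_+(g,\Phi)-Q_-(g,\Phi),\\
\cL_\Phi g&=Q(\Phi,g)+Q(g,\Phi)=\cK_\Phi g-\nu[\Phi]g .
\end{align*}
The operator $\cK_\Phi$ has an integral kernel $k_\Phi(v,\xi)$, linear in $\Phi$. Fix $m>0$, and let $\bar k\ge0$ be the kernel of
\[
g\mapsto Q_+(W_m,g)+Q_+(g,W_m)+Q_-(g,W_m).
\]
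Then $|\Phi|\le W_m$ implies $|k_\Phi|\le\bar k$. Grad's kernel estimates, in the form given in \cite[Section 2]{DHWY}, yield after a dilation in $v$
\begin{equation}\label{kloc}
\bar k(v,\xi)\le C_N|v-\xi|^{-(3-\gamma)/2}\qquad\text{for }|v|,|\xi|\le N .
\end{equation}
Note that $(3-\gamma)/2<3$. We split $\cK_\Phi=\cA_\Phi+\cB_\Phi$, where $\cA_\Phi$ has kernel $k_\Phi\mathbf 1_{E_N}$ and
\[
E_N=\{|v|\le N,\ |\xi|\le N,\ |v-\xi|\ge1/N\}.
\]
The kernel of $\cA_\Phi$ is bounded and compactly supported. The next lemma shows that $\cB_\Phi$ is small.

\begin{lemma}\label{split}
For $0<a<m$,
\[
\int\bar k(v,\xi)W_a(\xi)\,d\xi\le C\jp v^\gamma W_a(v),\qquad
\int\frac{\bar k(v,\xi)}{W_a(v)}\,dv\le C\frac{\jp\xi^\gamma}{W_a(\xi)} .
\]
If $\bar k$ is replaced by $\bar k\mathbf 1_{E_N^c}$, both bounds hold with constants tending to $0$ as $N\to\infty$.
\end{lemma}

We also use three classical facts; see \cite{Guo03} and \cite[Section 2]{DHWY}. For a Maxwellian $M$, write $L_Mh=-M^{-1/2}\cL_M(\sqrt Mh)=\nu[M]h-K_Mh$, where
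\begin{equation}\label{Ksym}
K_Mh=\iint B\sqrt{M(v_*)}\Big\{\sqrt{M(v_*')}h(v')+\sqrt{M(v')}h(v_*')-\sqrt{M(v)}h(v_*)\Big\}d\omega dv_* .
\end{equation}
First, $L_M\ge0$ on $L^2_v$. Second, each of the three terms in \eqref{Ksym} is bounded on $L^2_v$. Third, $\langle L_\mu h,h\rangle\ge C^{-1}\|\jp v^{\gamma/2}h\|^2_{L^2}$ when the moments of $\sqrt\mu h$ vanish.

Let $\cS$ be the Fr\'echet space of smooth functions $g(v)$ with $\|\partial^\alpha g\|_a<\infty$ for all $\alpha$ and all $a<1/2$. By \eqref{QW} and translation invariance, $Q$ maps $\cS\times\cS$ continuously into $\cS$. The following estimate is of Grad--Caflisch type; compare \cite{Caf,JLT}.

\begin{lemma}\label{inverse}
The operator $\cL_\mu$ has a continuous inverse on the subspace of $\cS$ on which the moments vanish.
\end{lemma}

\section{Focusing Flows of Small Amplitude}

We consider the Euler equations of a monatomic gas, with density $\rho$, velocity $u$, temperature $\Theta$ and pressure $\rho\Theta$.

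\begin{proposition}\label{euler}
For every $\eta>0$ and $A>0$ there are $T>0$ and a $C^\infty$ solution on $[0,T]\times\R^3$, with $\rho>0$ and $\Theta=\rho^{2/3}$, which equals $(1,0,1)$ for large $|x|$ and satisfies
\[
\|(\rho-1,u,\Theta-1)(0)\|_{L^\infty}\le\eta,\qquad \rho(T,0)\ge A,\qquad u(T,0)=0 .
\]
\end{proposition}

We look for radial flows with $\rho=c^3$ and $\Theta=c^2$. In this section $u$ is the radial velocity. After rescaling velocity and time by the factor $\sqrt{5/3}$, the equations read
\begin{equation}\label{RI}
\big(\partial_t+(u\pm c)\partial_r\big)(u\pm3c)=\mp\frac{2uc}r,\qquad r=|x| .
\end{equation}

\subsection{The self-similar profile}

Substitute
\begin{equation}\label{ss}
(u,c)=(1-t)^{-\delta}(U,S)(y),\qquad y=r(1-t)^{\delta-1}.
\end{equation}
With $X=U+3S$, $Z=U-3S$, $V=(1-\delta)y+U$ and $\Delta=V-S$, system \eqref{RI} becomes
\begin{equation}\label{XZ}
(\Delta+2S)X'=-\delta X-\frac{2US}y,\qquad \Delta Z'=-\delta Z+\frac{2US}y .
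\end{equation}
Where $V^2\ne S^2$, this is equivalent to
\begin{equation}\label{US}
\begin{aligned}
(V^2-S^2)U'&=-\delta UV+3\delta S^2+\frac{2S^2U}y,\\
(V^2-S^2)S'&=-S\Big\{V\Big(\delta+\frac{2U}{3y}\Big)-\frac{\delta U}3\Big\}.
\end{aligned}
\end{equation}
The system is invariant under $(y,U,S)\mapsto\lambda(y,U,S)$, and this scaling preserves $U'$ and $S'$.

\begin{lemma}\label{profile}
For all small $\delta>0$, system \eqref{XZ} has a solution in $C^1([0,\infty))$ with $S>0$, $U(0)=0$, $S(0)=1$ and
\begin{equation}\label{psmall}
|U|+|S-1|+|U'|+|S'|\le C\sqrt\delta\qquad\text{on }[0,9].
\end{equation}
There is $y_s=1+O(\sqrt\delta)$ with $\Delta(y_s)=0$, and the functions $U(|x|)x/|x|$ and $S(|x|)$ are smooth on $\{|x|\ne y_s\}$.
\end{lemma}

\noindent{\bf Proof.} {\it Step 1. Near the center.} Put $s=y^2$, $U=yh(s)$ and $p=1-\delta+h$. Then \eqref{US} takes the form
\[
2s\frac{dh}{ds}+3h=-3\delta+s\Phi_1,\qquad \frac{dS}{ds}=\Phi_2,
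\]
where
\[
\Phi_1=\frac{\delta hp-2p^2h-3\delta p^2}{S^2-sp^2},\qquad
\Phi_2=\frac{S\{p(\delta+2h/3)-\delta h/3\}}{2(S^2-sp^2)} .
\]
Both are analytic near $(s,h,S)=(0,0,1)$ and of size $O(\delta+|h|)$. The integral equations
\[
h(s)=-\delta+\frac s2\int_0^1\tau^{3/2}\Phi_1(\tau s)\,d\tau,\qquad S(s)=1+s\int_0^1\Phi_2(\tau s)\,d\tau
\]
define a contraction on holomorphic functions with $|h|,|S-1|\le2\delta$, on a disc whose radius does not depend on $\delta$. Outside that disc and up to $y=1/2$, \eqref{US} is a regular system, solved by $(U,S)=(0,1)$ when $\delta=0$. We obtain a solution on $[0,1/2]$ which is smooth in $x$ and is $O(\delta)$-close to $(0,1)$ in $C^1$.

\smallskip
{\it Step 2. Far from the center.} Solve \eqref{US} for $y\ge10$ with $(U,S)(10)=(0,1)$. The function $S$ stays positive because its equation has the factor $S$. We have $U'>0$ whenever $U=0$, so $U\ge0$. Hence $S'\le0$, $V\ge9$ and $V^2-S^2\ge V^2/2$. It follows that $U'\le Cy^{-2}(1+U)$, and the solution exists on $[10,\infty)$.

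\smallskip
{\it Step 3. Up to the sonic point.} We continue the first solution to the right from $y_0=1/2$ and the second to the left from $y_0=10$, as long as $\Delta\ne0$. Let $q=Z'$. In both cases $|q(y_0)|<C_0\delta$. By \eqref{XZ},
\begin{equation}\label{alg}
\frac{2US}y=\delta Z+\Delta q,\qquad X'=-\frac{2\delta U+\Delta q}{\Delta+2S},\qquad \Delta'=1-\delta+\frac{X'+2q}3 .
\end{equation}
Differentiating the second equation of \eqref{XZ} gives
\[
\Delta q'=-\frac23q^2-\frac{\delta Z}y+q\Big(\frac{2U}{3y}-\delta-\frac{2\Delta}y\Big)+X'\Big(\frac{S+U/3}y-\frac q3\Big).
\]
Eliminate $2U/(3y)$ and $X'$ by \eqref{alg}. The result is
\begin{equation}\label{ric}
\Delta q'=P+\Delta a_2q,\qquad P=\delta a_0+\delta a_1q-\frac23q^2,
\end{equation}
where
\begin{gather*}
a_0=\frac1y\Big(3S-U-\frac{2U(S+U/3)}{\Delta+2S}\Big),\qquad a_1=\frac Z{3S}-1+\frac{2U}{3(\Delta+2S)},\\
a_2=\frac q{3S}-\frac2y-\frac1{\Delta+2S}\Big(\frac{S+U/3}y-\frac q3\Big).
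\end{gather*}
In the region
\begin{equation}\label{region}
1/2\le y\le10,\qquad |U|+|S-1|\le1/100,\qquad |q|\le1,
\end{equation}
we have $\Delta+2S\ge1$, $1/4\le a_0\le7$ and $|a_1|,|a_2|\le K$, with $K$ an absolute constant. So for small $\delta$,
\begin{equation}\label{signs}
P>0\ \text{ if }|q|\le\tfrac12\sqrt\delta,\qquad P<0\ \text{ if }|q|\ge4\sqrt\delta .
\end{equation}
Let $\ell=|y-y_0|$. For both solutions, \eqref{ric} gives
\[
\Big|\frac{dq}{d\ell}+\frac P{|\Delta|}\Big|\le K|q| .
\]
By \eqref{signs}, $q$ cannot reach either barrier in
\begin{equation}\label{barrier}
-4\sqrt\delta\,e^{K\ell}<q<C_0\delta e^{K\ell}.
\end{equation}
With \eqref{alg}, this shows that $X'$, $Z'$, $U$ and $S-1$ are $O(\sqrt\delta)$. Thus the solutions remain in \eqref{region}, with $\Delta=y-1+O(\sqrt\delta)$ and $\Delta'=1+O(\sqrt\delta)$. Each therefore extends as a Lipschitz function to a point $y_s=1+O(\sqrt\delta)$ where $\Delta=0$.

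\smallskip
{\it Step 4. Matching.} By \eqref{alg}, the end state satisfies $(1-\delta)y_s=S-U$ and $2US=\delta y_sZ$. The ratio $\kappa=U/S$ then solves
\[
2(1-\delta)\kappa=\delta(1-\kappa)(\kappa-3),
\]
which has exactly one root near $0$. So the two end states $(y_s,U,S)$ are proportional. After rescaling the outer solution by a factor $1+O(\sqrt\delta)$, they coincide.

It remains to match the derivatives. The variable $\sigma=\int d\ell/|\Delta|$ tends to $\infty$ as $y\to y_s$, and
\[
\frac{dq}{d\sigma}=-P_s(q)+o(1),
\]
where $P_s$ is the quadratic $P$ with its coefficients taken at the end state. These coefficients are invariant under the scaling. By \eqref{signs}, $P_s$ has roots $q_-<0$ and $q_+>\frac12\sqrt\delta$. By \eqref{barrier}, $q$ is bounded and $q\le C\delta<q_+$. In that range $-P_s(q)$ has the sign of $q_--q$. Hence $q\to q_-$ from both sides. By \eqref{alg}, $X'$ also has the same limit from both sides, so the glued solution is $C^1$. $\hfill\Box$

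\subsection{Truncation and smoothing}

We use the classical $C^1$ theory of diagonal quasilinear hyperbolic systems on the line, with smooth coefficients and data that are constant near $\pm\infty$; see \cite{LY}. A $C^1$ solution is unique in its domain of determinacy, and it is smooth as long as it exists if its data are smooth. If a $C^1$ solution exists on $[0,T]$, then all data close to its data in $C^1$ give solutions on $[0,T]$ that are close to it in $C^1$. For the last statement, one first obtains uniform closeness. One then applies Gronwall's inequality to the semilinear equations for the derivatives along characteristics, using the uniform continuity of the derivatives of the given solution.

\medskip
\noindent{\bf Proof of Proposition \ref{euler}:} Let $(\bar u,\bar c)$ be the solution \eqref{ss}. It is $C^1$ for $t<1$ and smooth off the curve $\Gamma=\{r=y_s(1-t)^{1-\delta}\}$. Since $\Delta(y_s)=0$, this curve is a characteristic of speed $\bar u-\bar c$.

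Take $\zeta\in C_c^\infty((3/2,9))$ with $\zeta=1$ on $[2,8]$. Solve \eqref{RI} on the line with data $(\zeta U,\,1+\zeta(S-1))$, replacing $1/r$ by a smooth function which equals $1/r$ for $r\ge2$ and vanishes for $r\le0$. By \eqref{psmall}, for small $\delta$ there is a smooth solution on $[0,1]$, close to $(0,1)$, with speeds at most $2$ in modulus. It equals $(\bar u,\bar c)$ for $4\le r\le6$ and $(0,1)$ for $r\ge11$. We use it in place of $(\bar u,\bar c)$ for $r\ge5$ and keep the notation. The initial data now differ from $(0,1)$ by $O(\sqrt\delta)$ everywhere. Fix $\delta$ small in terms of $\eta$, and then $T<1$ with $(1-T)^{-3\delta}\ge A$.

Let $3r_0=y_s(1-T)^{1-\delta}$. Extend $(\bar u,\bar c)$ and $1/r$ smoothly from $r\ge r_0$ to the line, keeping $\bar c>0$ and making them constant for $r\le0$. The extension is a $C^1$ solution on $[0,T]$ of \eqref{RI} with a smooth forcing term supported in $r\le r_0$. Approximate its data in $C^1$ by smooth data that differ from them only where $|r-y_s|\le1/n$. For large $n$, the solution with the same forcing is smooth on $[0,T]$ and has $c>0$.

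This solution coincides with $(\bar u,\bar c)$ to the left of the characteristic of speed $\bar u-\bar c$ starting at $y_s-1/n$. That characteristic converges to $\Gamma$, so for large $n$ the two solutions agree on $r\le2r_0$. Use the new solution for $r\ge r_0$ and \eqref{ss} for $r\le2r_0$. This is a smooth Euler flow on $[0,T]\times\R^3$, at rest for large $r$, with $\rho(T,0)=(1-T)^{-3\delta}$. Undoing the rescaling by $\sqrt{5/3}$ finishes the proof. $\hfill\Box$

\section{The Euler Limit with Large Temperature Variation}

In this section $(\rho,u,\Theta)$ is any smooth Euler solution on $[0,T]\times\R^3$, with $\rho,\Theta>0$, which equals $(1,0,1)$ for large $|x|$. Let
\[
M=\rho\,(2\pi\Theta)^{-3/2}e^{-|v-u|^2/(2\Theta)},
\]
and fix $a>0$ with $8a\max\Theta<1$. Constants may depend on the Euler solution. We shall solve
\begin{equation}\label{Beps}
\eps DF^\eps=Q(F^\eps,F^\eps).
\end{equation}

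\subsection{The approximate solution}

We use the Hilbert expansion $G=\sum_{i=0}^3\eps^iG_i$, where $G_0=M$ and
\[
\cL_MG_i=DG_{i-1}-\sum_{j+l=i,\ j,l\ge1}Q(G_j,G_l),\qquad i=1,2,3 .
\]
In the variable $(v-u)/\sqrt\Theta$, the operator $\cL_M$ is a scalar multiple of $\cL_\mu$. By Lemma \ref{inverse}, the $i$-th equation is solvable when the moments of $DG_{i-1}$ vanish. For $i=1$ these are the Euler equations. For $i=2,3$ they are the linearized Euler equations for the moments of $G_{i-1}$, with a smooth compactly supported source. This is a symmetrizable hyperbolic system, which we solve with zero data. We set the moments of $G_3$ equal to zero.

In the variable $(v-u)/\sqrt\Theta$, each $G_i$ is then a smooth function of $(t,x)$ with values in $\cS$. Consequently
\begin{equation}\label{res}
\eps DG=Q(G,G)+\eps^4E,
\end{equation}
the functions $G_1,G_2,G_3,E$ vanish for large $|x|$, and for every $s\in(0,1)$ and every $\alpha$,
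\begin{equation}\label{Gi}
|\partial^\alpha_{t,x,v}G_i|+|\partial^\alpha_{t,x,v}E|\le C_{\alpha,s}M^{1-s}.
\end{equation}

\subsection{The linear estimate}

For $g(t,x,v)$ define
\[
[g](t,v)=\Big(\sum_{|\alpha|\le2}\eps^{2|\alpha|}\|\partial_x^\alpha g(t,\cdot,v)\|^2_{L^2_x}\Big)^{1/2},\qquad
\tn g=\sup_{t\le T,\,v}\frac{[g](t,v)}{W_a(v)} .
\]
This is the $H^2$ norm in the variable $x/\eps$, multiplied by $\eps^{3/2}$. So Sobolev's inequality, Minkowski's inequality and \eqref{QW} give
\begin{equation}\label{sob}
|g|\le C\eps^{-3/2}[g],\qquad \tn{\jp v^{-\gamma}Q(g,\tilde g)}\le C\eps^{-3/2}\tn g\,\tn{\tilde g}.
\end{equation}

\begin{lemma}\label{linear}
For small $\eps$, the problem
\[
\eps DR=Q(G,R)+Q(R,G)+H,\qquad R(0)=R_0,
\]
has a unique solution on $[0,T]$ with $\tn R<\infty$ whenever the right side of \eqref{lin} is finite, and
\begin{equation}\label{lin}
\tn R\le C\big(\tn{R_0}+\eps^{-1}\tn{\jp v^{-\gamma}H}\big).
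\end{equation}
\end{lemma}

\noindent{\bf Proof.} Put $\nu=\nu[M]$, $\cA=\cA_M$, $\cB=\cB_M$, $\cC=\cL_{G-M}$ and $\sigma=\tn{\jp v^{-\gamma}H}$. The equation is
\begin{equation}\label{Req}
\eps DR+\nu R=\cA R+\cB R+\cC R+H .
\end{equation}

{\it Step 1. Basic inequalities.} We have $\nu\ge C^{-1}\jp v^\gamma$ and $|\partial_x^\alpha\nu|\le C\jp v^\gamma$. In the norm $[\,\cdot\,]$, each commutator with a derivative carries a factor $\eps$. An energy estimate in $x$ therefore gives, for small $\eps$,
\begin{equation}\label{damp}
\eps\partial_t[g]+\bar\nu[g]\le[\eps Dg+\nu g],\qquad \bar\nu=\nu_0\jp v^\gamma,
\end{equation}
with a fixed $\nu_0>0$.

By the choice of $a$, the functions $M$, $\sqrt M$, $D\sqrt M$, $G_i$ and their $x$-derivatives up to order two are bounded by $CW_{2a}$. Since $\partial_x^\alpha k_M=k_{\partial_x^\alpha M}$, Lemma \ref{split} applies with $m=2a$. Put
\[
|g|_1=\int\bar\nu\,[g]\,W_{a/2}^{-1}\,dv .
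\]
We can fix $N$, independently of $\eps$, so that
\begin{equation}\label{Bsmall}
[\cB g]\le\tfrac14\bar\nu W_a\tn g,\qquad \int[\cB g]W_{a/2}^{-1}\,dv\le\tfrac14|g|_1 .
\end{equation}
The operator $\cC$ obeys the same bounds with $C\eps$ in place of $1/4$. Moreover,
\begin{equation}\label{Abd}
[\cA g]+[M^{-1/2}\cA g]\le C\mathbf 1_{\{|v|\le N\}}\int_{|\xi|\le N}[g]\,d\xi .
\end{equation}

\smallskip
{\it Step 2. Reduction to an $L^1_v$ bound.} By \eqref{damp}--\eqref{Abd}, the Duhamel map of \eqref{Req} has Lipschitz constant at most $\frac12+C\tau/\eps$ in $\tn\cdot$ on intervals of length $\tau$. This gives existence and uniqueness on $[0,T]$. The same inequalities give
\[
\eps\partial_t[R]+\bar\nu[R]\le\bar\nu W_a\big(\tfrac12\tn R+CJ+C\sigma\big),\qquad J=\sup_{t\le T}\int_{|\xi|\le N}[R]\,d\xi ,
\]
and therefore
\begin{equation}\label{supJ}
\tn R\le C(\tn{R_0}+J+\sigma).
\end{equation}

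\smallskip
{\it Step 3. The $L^1_v$ bound.} Let $\|h\|^2=\int[h]^2dv$. By \eqref{Ksym}, the operators $\partial_x^\alpha K_M$, $|\alpha|\le2$, are dominated by a multiple of the sum of the three terms of \eqref{Ksym} for the Maxwellian $W_{4a}$. So they are bounded on $L^2_v$. Hence the problem
\begin{equation}\label{heq}
\eps Dh+L_Mh=M^{-1/2}\cA(R-\sqrt Mh),\qquad h(0)=0,
\end{equation}
is a bounded perturbation of the damped transport equation. It has a solution with $\|h\|$ bounded and $\|\jp v^{\gamma/2}h\|\in L^2(0,T)$. Subtracting from \eqref{Req}, we find that $g=R-\sqrt Mh$ satisfies
\begin{equation}\label{geq}
\eps Dg+\nu g=\cB g+\cC R+H-\eps(D\sqrt M)h,\qquad g(0)=R_0 .
\end{equation}

Apply $\eps^{|\alpha|}\partial_x^\alpha$ to \eqref{heq} and pair with $\eps^{|\alpha|}\partial_x^\alpha h$. The commutators contribute at most $C\eps\|\jp v^{\gamma_+/2}h\|^2$. As quadratic forms, $L_M\ge0$ and $L_M\ge C^{-1}\jp v^{\gamma_+}-C$. Hence $L_M\ge C_1\eps(C^{-1}\jp v^{\gamma_+}-C)$ whenever $C_1\eps\le1$. For $C_1$ large this absorbs the commutators, and \eqref{Abd} gives
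\begin{equation}\label{hest}
\eps\frac d{dt}\|h\|\le C\eps\|h\|+C_2|g|_1 .
\end{equation}
Next apply \eqref{damp} to \eqref{geq} and integrate against $W_{a/2}^{-1}$. By \eqref{Bsmall} and $|R|_1\le|g|_1+C\|h\|$, for small $\eps$,
\begin{equation}\label{gest}
\eps\frac d{dt}\int[g]W_{a/2}^{-1}\,dv+\frac12|g|_1\le C\eps\|h\|+C\sigma .
\end{equation}
Let $Y=\|h\|+2C_2\int[g]W_{a/2}^{-1}dv$. Adding \eqref{hest} and $2C_2$ times \eqref{gest} yields $Y'\le CY+C\sigma/\eps$. Thus
\[
J\le C\sup_{t\le T}Y\le C(\tn{R_0}+\sigma/\eps).
\]
Together with \eqref{supJ}, this proves \eqref{lin}. $\hfill\Box$

\subsection{The nonlinear problem}

\begin{proposition}\label{limit}
Let $\tn{R_0}\le K\eps^3$ with $K$ fixed. For small $\eps$, equation \eqref{Beps} has a solution on $[0,T]$ with $F^\eps(0)=G(0)+R_0$ and
\[
|F^\eps-M|\le C\eps W_a .
\]
\end{proposition}

\noindent{\bf Proof.} By \eqref{res}, $G+R$ solves \eqref{Beps} if $R$ solves the problem of Lemma \ref{linear} with $H=Q(R,R)-\eps^4E$. By \eqref{Gi}, \eqref{sob} and \eqref{lin}, the corresponding map sends $R$ to a function of norm at most
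\[
C_K\eps^3+C\eps^{-5/2}\tn R^2 .
\]
It therefore preserves the ball $\tn R\le2C_K\eps^3$, and its Lipschitz constant there is $O(\eps^{1/2})$. The fixed point satisfies $|R|\le C\eps^{3/2}W_a$ by \eqref{sob}, while $|G-M|\le C\eps W_a$. $\hfill\Box$

\section{Growth and Generic Unboundedness}

\subsection{Formation of a heavy tail}

Call a Maxwellian $M_*(v)$ \emph{hot} if it has zero mean velocity and temperature at least $8$.

\begin{lemma}\label{tail}
For each hot Maxwellian $M_*$, of density $\rho_*$, there is $\sigma_*>0$ with the following property. Suppose a solution of \eqref{B} with continuous datum satisfies
\begin{equation}\label{reach}
\sup_{t_0-1\le t\le t_0}\ \sup_{|x-x_0|\le2}\ \sup_{v}\ \jp v^5|F(t,x,v)-M_*(v)|<\sigma_*
\end{equation}
for some $x_0$ and some $t_0\in[1,T^*)$. Then $\rho_F(t_0,x_0)>\rho_*-1$, and $F(t_0,x_0,v)\ge e^{-|v|^2/8}$ for all large $|v|$.
\end{lemma}

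\noindent{\bf Proof.} The density bound holds once $\sigma_*$ is small. If $\sigma_*\le1$, then $\nu[F]\le\Lambda\jp v$ on the cylinder in \eqref{reach}, with $\Lambda$ depending only on $M_*$ and $B$. Put $\varphi(v)=\exp(-|v|^2/8+|v|)$ and $r_n=(10/9)^nr_0$, with $r_0$ large, and let
\[
\Omega_n=\Big\{t_0-1+\sum_{j<n}r_j^{-2}\le t\le t_0,\quad |x-x_0|\le2-\sum_{j<n}r_{j+1}r_j^{-2}\Big\}.
\]
For large $r_0$, every $\Omega_n$ contains $(t_0,x_0)$. We prove by induction that
\begin{equation}\label{ind}
F\ge\varphi\qquad\text{on }\Omega_n\times\{r_0/3\le|v|\le r_n\}.
\end{equation}

Assume \eqref{ind}, and let $r_n\le|v|\le r_{n+1}$, $|v_*|\le1$ and $\pi/6\le\theta\le\pi/3$. We have $|v'-v_*|=|v-v_*|\sin\theta$ and $|v_*'-v_*|=|v-v_*|\cos\theta$. So for large $r_0$,
\[
\tfrac13|v|\le|v'|,|v_*'|\le\tfrac9{10}|v|,\qquad |v'|+|v_*'|\ge\tfrac43|v| .
\]
Thus \eqref{ind} applies at $v'$ and $v_*'$. Conservation of energy gives $\varphi(v')\varphi(v_*')\ge e^{-1/8}e^{|v|/3}\varphi(v)$, and hence
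\[
Q_+(F,F)\ge C^{-1}|v|^{-3}e^{|v|/3}\varphi(v)\qquad\text{on }\Omega_n .
\]
The backward characteristic of velocity $v$ from a point of $\Omega_{n+1}$ stays in $\Omega_n$ for a time $r_n^{-2}$. Integrating along it and using $F\ge0$, we obtain on $\Omega_{n+1}$
\[
F\ge C^{-1}r_n^{-2}e^{-\Lambda\jp vr_n^{-2}}|v|^{-3}e^{|v|/3}\varphi(v)\ge\varphi(v),
\]
provided $r_0$ is large in terms of $\Lambda$ and $B$. This is the inductive step.

Since $M_*$ is hot, we may also require $M_*\ge2\varphi$ for $|v|\ge r_0/3$. Fix such an $r_0$. Then \eqref{ind} holds for $n=0$ if $\sigma_*$ is small enough. $\hfill\Box$

\subsection{Growth from small amplitude}\leavevmode

\medskip
\noindent{\bf Proof of Theorem \ref{thm1}:} Take the flow of Proposition \ref{euler} with initial perturbation at most $\eta_1\le1/10$ and with $\rho(T,0)\ge A+23$. Its temperature at $(T,0)$ is at least $23^{2/3}>8$, so $M_*=M(T,0,\cdot)$ is hot. Choose $\chi\in C_c^\infty(\R^3)$, $\chi\ge0$, equal to $1$ on a ball outside which $G(0)=\mu$. Set
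\[
F_0^\eps=G(0)+\eps^3\chi(x)\mu^{3/4}.
\]

This function is positive for small $\eps$. Indeed, \eqref{Gi} with $s=1/40$ gives $|G-M|\le C_3\eps M^{1-s}$. Where $M^s\ge2C_3\eps$, we have $G\ge M/2$. Elsewhere, at $t=0$,
\[
|G-M|\le C\eps^4M^{1-4s}\le C\eps^4\mu^{3/4},
\]
because $(1-4s)/\Theta(0,x)\ge9/11>3/4$. The added term dominates this error.

Since $a<1/8$, Proposition \ref{limit} applies and gives a solution $F^\eps$. Then
\[
F(t,x,v)=F^\eps(\eps t,\eps x,v)
\]
solves \eqref{B} on $[0,t_0]$, where $t_0=T/\eps$. Its datum is smooth, positive and equal to $\mu$ for large $|x|$.

The part $(M(0,\eps x,v)-\mu)/\sqrt\mu$ of $f_0$ and its $v$-derivatives contribute at most $C_{k,\beta}\eta_1$ to \eqref{small}, with $C_{k,\beta}$ independent of the flow. Every $x$-derivative, and every other part of $f_0$, carries a factor $\eps$. So \eqref{small} holds if we choose first $\eta_1$ and then $\eps$ small.

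Finally, on the cylinder $[t_0-1,t_0]\times\{|x|\le2\}$, the point $(\eps t,\eps x)$ is within $3\eps$ of $(T,0)$. Hence $|F-M_*|\le C\eps W_a$ there. For small $\eps$ this gives \eqref{reach} with $x_0=0$, and Lemma \ref{tail} yields \eqref{large}. The tail bound implies $\|w_\beta f(t_0)\|_{L^\infty}=\infty$, so $T_\beta\le t_0$. $\hfill\Box$

\subsection{Generic data}\leavevmode

\medskip
\noindent{\bf Proof of Theorem \ref{thm2}:} For $A\in\mathbb N$, let $\mathcal O_A$ be the set of data in $\cD$ whose solution satisfies \eqref{reach} for some $t_0$, $x_0$ and some hot $M_*$ with $\rho_*\ge A+1$. This set is open by Proposition \ref{local}(b). By Lemma \ref{tail}, its elements have $T_\beta<\infty$ and $\sup\rho_F>A$. We claim that
\begin{equation}\label{dense}
\{F_0\in\cD:\ T^*=\infty\}\subset\overline{\mathcal O_A}.
\end{equation}

Let $F^1$ be a global solution with datum in $\cD$, and let $\eta>0$. The preceding proof provides a solution $F^2$ with $F_0^2\in\cD$ and $\|w_\beta f_0^2\|_{L^\infty}\le\eta$, which satisfies \eqref{reach} at some $(t_0,0)$ with $\rho_*\ge A+1$. Choose $\psi\in C_c^\infty(\R^3)$, $0\le\psi\le1$, equal to $1$ on the spatial support of $f_0^2$. Let a tilde denote translation in space by $x_0$, and put
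\[
F_0=(1-\tilde\psi)F_0^1+\tilde\psi\tilde F_0^2\in\cD,\qquad G=F^1+\tilde F^2-\mu .
\]
As $|x_0|\to\infty$, the distance from $F_0$ to $F_0^1$ is at most $\eta+o(1)$. Also
\[
F_0-G(0)=\tilde\psi(\mu-F_0^1),
\]
\[
Q(G,G)-DG=Q(F^1-\mu,\tilde F^2-\mu)+Q(\tilde F^2-\mu,F^1-\mu).
\]
By Proposition \ref{local}(c) and \eqref{QW}, both right sides tend to zero in $\|\cdot\|_a$ for some fixed $a>0$, uniformly for $t\le t_0$. By Proposition \ref{local}(b), the solution $F$ with datum $F_0$ exists on $[0,t_0]$ for large $|x_0|$, and $\sup_{t\le t_0}\|F-G\|_{a/2}\to0$. On $\{|x-x_0|\le2\}$ we also have $G-\tilde F^2=F^1-\mu\to0$ with a Gaussian weight. So $F$ satisfies \eqref{reach} at $(t_0,x_0)$ once $|x_0|$ is large. Since $\eta$ was arbitrary, \eqref{dense} follows.

The boundary $\overline{\mathcal O_A}\setminus\mathcal O_A$ of an open set is nowhere dense. By \eqref{dense}, it contains all data with $T_\beta=\infty$, which proves (a). It also contains all data with $T^*=\infty$ and $\rho_F\le A$. Taking the union over $A\in\mathbb N$ proves (b). $\hfill\Box$

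\section{Appendix}

\subsection{Estimates on the linearized operator}\leavevmode

\medskip
\noindent{\bf Proof of Lemma \ref{split}:} For $p,q>0$ let
\[
I_{p,q}(v)=\iint B\,W_p(v_*)\{W_q(v')+W_q(v_*')+W_q(v)\}\,d\omega dv_*\le C\jp v^\gamma .
\]
By conservation of energy, the first integral in the lemma equals $W_a(v)I_{a,m-a}(v)$. By the change of variables $(v,v_*)\leftrightarrow(v',v_*')$, the second equals $W_a(\xi)^{-1}I_{m-a,a}(\xi)$. This proves the two bounds.

Moreover, $I_{p,q}(v)=o(\jp v^\gamma)$ as $|v|\to\infty$. Indeed, the region $|v_*|>|v|/2$ contributes an exponentially small amount. On its complement $B\le C\jp v^\gamma$, and dominated convergence applies, because $|v'|,|v_*'|\to\infty$ for fixed $v_*$ and fixed $\theta$ with $\sin\theta\cos\theta\ne0$.

It therefore suffices to treat the kernel $\bar k\mathbf 1_{E_N^c}$ when the free variable lies in a fixed ball. The part $|v-\xi|<1/N$ tends to zero by \eqref{kloc}. Where the integration variable exceeds $N$ in modulus, use the first bound with some $a'<a$ and the second with some $a'\in(a,m)$. Each gains a factor $e^{-|a-a'|N^2}$. $\hfill\Box$

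\medskip
\noindent{\bf Proof of Lemma \ref{inverse}:} Let $k$ have vanishing moments, with $\|k\|_a<\infty$ for all $a<1/2$. By coercivity there is a unique $g$ with vanishing moments, $\jp v^{\gamma/2}g/\sqrt\mu\in L^2$ and $\cL_\mu g=k$. With $\nu=\nu[\mu]$,
\[
g=\nu^{-1}\cB_\mu g+\nu^{-1}(\cA_\mu g-k).
\]
Fix $1/4<a<a'<1/2$. By Lemma \ref{split} with $m=1/2$, for large $N$ the operator $\nu^{-1}\cB_\mu$ has norm at most $1/2$ both on $L^1(\nu W_{1/8}^{-1}dv)$, which contains $g$, and for $\|\cdot\|_a$. The Neumann series gives $\|g\|_a\le C\|k\|_{a'}$.

Now let $k\in\cS$. For $0<|h|\le1$ write $g^h=g(\cdot+h)$ and $d_hg=(g^h-g)/|h|$. By translation invariance,
\[
\cL_\mu d_hg=d_hk-Q(d_h\mu,g^h)-Q(g^h,d_h\mu),
\]
and the moments of $d_hg$ are bounded uniformly in $h$. The estimate just proved bounds $\|d_hg\|_a$, and hence $\|\nabla g\|_a$, for all $a<1/2$. Differentiating the equation and repeating the argument gives all higher derivatives. $\hfill\Box$

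\subsection{Local theory}\leavevmode

\medskip
\noindent{\bf Proof of Proposition \ref{local}:} For $0\le t\le T$ and $\Lambda>0$ put
\[
\mathcal W(t,v)=e^{\Lambda t}W_{a-at/(2T)}(v),\qquad \|R\|_{\mathcal W}=\|R/\mathcal W\|_{L^\infty}.
\]
Since $\partial_t\mathcal W=(\Lambda+a|v|^2/(2T))\mathcal W$, estimate \eqref{QW} gives
\begin{equation}\label{duh}
\Big\|\int_0^t|Q_\pm(R,\tilde R)|(s,x-(t-s)v,v)\,ds\Big\|_{\mathcal W}\le C_a\kappa\,\|e^{\Lambda t}R\|_{\mathcal W}\|\tilde R\|_{\mathcal W},
\end{equation}
where
\[
\kappa=\sup_v\frac{\jp v}{\Lambda+a|v|^2/(2T)} .
\]
The factor $e^{\Lambda t}$ may be placed on either function.

(a) For $\Lambda=1/T$ we have $\kappa=O(T)$. So the Picard iteration converges for small $T$, depending only on $a$ and $\|F_0\|_a$, to a continuous solution. For fixed $T$, $\kappa\to0$ as $\Lambda\to\infty$, while $\|e^{\Lambda t}F\|_{\mathcal W}\le\sup_t\|F(t)\|_a$. Applied to the difference of two solutions, \eqref{duh} gives uniqueness, and hence continuity on all of $[0,T]$. The negative part $F^-$ satisfies
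\[
DF^-\le Q_+(|F|,F^-)+Q_+(F^-,|F|)+Q_-(|F|,F^-),\qquad F^-(0)=0,
\]
so it vanishes by the same estimate.

(b) The difference $R=F-G$ must solve $DR=Q(G,R)+Q(R,G)+Q(R,R)-E$. Choose $\Lambda$ so that, by \eqref{duh}, the linear part of the Duhamel map has norm at most $1/2$. For small $d$, this map is a contraction on a ball $\|R\|_{\mathcal W}\le Cd$.

(c) Choose $a\le1/8$ with $\sup_{t\le T}\|F(t)\|_{2a}<\infty$. The function $R=F-\mu$ solves $DR=Q(F,R)+Q(R,\mu)$. Let
\[
d_\infty=\lim_{r\to\infty}\ \sup_{t\le T,\ |x|\ge r,\ v}|R|/\mathcal W .
\]
Velocities $|v|\ge N$ contribute at most $Ce^{-aN^2}$. For $|v|\le N$, the backward characteristics from $\{|x|\ge r\}$ stay in $\{|x|\ge r-NT\}$. The operator $Q$ is local in $x$, and the datum tends to $\mu$ at infinity. So for large $\Lambda$, \eqref{duh} gives $d_\infty\le Ce^{-aN^2}+d_\infty/2$. Letting $N\to\infty$ yields $d_\infty=0$. $\hfill\Box$

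\begin{thebibliography}{99}

\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.

\bibitem{Caf} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. {\bf 33} (1980), 651--666.

\bibitem{CGSZ} X. Chen, Y. Guo, S. Shen, Z. Zhang, \emph{Sharp $H^s_x$ ill-posedness of the hard-sphere Boltzmann equation}, arXiv:2606.01331.

\bibitem{CSZ} X. Chen, S. Shen, Z. Zhang, \emph{Sharp global stability for the hard-sphere Boltzmann equation near equilibrium}, arXiv:2610.38759.

\bibitem{DV} L. Desvillettes, C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. {\bf 159} (2005), 245--316.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. {\bf 130} (1989), 321--366.

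\bibitem{DHWY} R. Duan, F. Huang, Y. Wang, T. Yang, \emph{Global well-posedness of the Boltzmann equation with large amplitude initial data}, Arch. Ration. Mech. Anal. {\bf 225} (2017), 375--424; arXiv:1603.06037.

\bibitem{DKL} R. Duan, G. Ko, D. Lee, \emph{The Boltzmann equation with a class of large-amplitude initial data and specular reflection boundary condition}, J. Stat. Phys. {\bf 190} (2023).

\bibitem{DuLi} R. Duan, S. Liu, \emph{The Boltzmann equation for uniform shear flow}, Arch. Ration. Mech. Anal. {\bf 242} (2021), 1947--2002.

\bibitem{DW} R. Duan, Y. Wang, \emph{The Boltzmann equation with large-amplitude initial data in bounded domains}, Adv. Math. {\bf 343} (2019), 36--109.

\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, \emph{Factorization of non-symmetric operators and exponential H-theorem}, M\'em. Soc. Math. Fr. {\bf 153} (2017).

\bibitem{Guo03} Y. Guo, \emph{Classical solutions to the Boltzmann equation for molecules with an angular cutoff}, Arch. Ration. Mech. Anal. {\bf 169} (2003), 305--353.

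\bibitem{Guo10} Y. Guo, \emph{Bounded solutions for the Boltzmann equation}, Quart. Appl. Math. {\bf 68} (2010), 143--148.

\bibitem{GJJ} Y. Guo, J. Jang, N. Jiang, \emph{Acoustic limit for the Boltzmann equation in optimal scaling}, Comm. Pure Appl. Math. {\bf 63} (2010), 337--361.

\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, \emph{A kinetic concentration criterion for large-data Boltzmann dynamics}, arXiv:2610.12093.

\bibitem{Je} H. K. Jenssen, \emph{Amplitude blowup in compressible Euler flows without shock formation}, arXiv:2501.09037.

\bibitem{JT} H. K. Jenssen, C. Tsikkou, \emph{Radially symmetric non-isentropic Euler flows: continuous blowup with positive pressure}, arXiv:2211.04309.

\bibitem{JLT} N. Jiang, Y.-L. Luo, S. Tang, \emph{Grad--Caflisch pointwise decay estimates revisited}, 2025.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

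\bibitem{LY} T.-T. Li, W.-C. Yu, \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}, Duke University Mathematics Series V, 1985.

\bibitem{Li} Z. Li, \emph{Large amplitude solutions in $L^p_vL^\infty_TL^\infty_x$ to the Boltzmann equation for soft potentials}, arXiv:2109.00752.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I: smooth self-similar inviscid profiles}, Ann. of Math. {\bf 196} (2022), 567--778.

\bibitem{Mo} C. Mouhot, \emph{Quantitative lower bounds for the full Boltzmann equation, Part I: periodic boundary conditions}, Comm. Partial Differential Equations {\bf 30} (2005), 881--917.

\bibitem{OAI} OpenAI, \emph{Nonuniqueness for the periodic hard-sphere Boltzmann equation}, preprint, 2026, github.com/openai/math.

\bibitem{PW} A. Pulvirenti, B. Wennberg, \emph{A Maxwellian lower bound for solutions to the Boltzmann equation}, Comm. Math. Phys. {\bf 183} (1997), 145--160.

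\bibitem{Uk} S. Ukai, \emph{On the existence of global solutions of mixed problem for non-linear Boltzmann equation}, Proc. Japan Acad. {\bf 50} (1974), 179--184.

\bibitem{UY} S. Ukai, T. Yang, \emph{The Boltzmann equation in the space $L^2\cap L^\infty_\beta$: global and time-periodic solutions}, Anal. Appl. {\bf 4} (2006), 263--310.

\bibitem{Zhu} Y. Zhu, \emph{Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one}, arXiv:2612.02164.

\end{thebibliography}
\end{document}
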